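\documentclass[reqno,11pt]{amsart}

\usepackage{enumerate}
\usepackage{amsmath}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{ques}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{example}[thm]{Example}

\newcommand\C{{\mathbb C}}
\newcommand\D{{\mathbb D}}
\newcommand\M{{\mathcal M}}
\newcommand\Hc{{\mathcal H}}
\newcommand\Rc{{\mathcal R}}
\newcommand\Sc{{\mathcal S}}
\newcommand\Lc{{\mathcal L}}
\newcommand\Bc{{\mathcal B}}
\newcommand\eps{\epsilon}
\newcommand\Sim{\operatorname{Sim}}
\newcommand\Nil{\operatorname{Nil}}
\newcommand\supp{\operatorname{supp}}
\newcommand\dist{\operatorname{dist}}
\newcommand\diag{\operatorname{diag}}

\begin{document}

\title[Brown measure and similarity orbits]{Brown measure and closures of similarity orbits in II$_1$ factors}
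\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the norm closure of the similarity orbit of every operator without eigenvalues in a II$_1$ factor.
The answer involves only the spectrum and the Fuglede--Kadison determinant.
It follows that spectrum and Brown measure classify these operators completely up to approximate similarity.
For example, Voiculescu's circular operator, which is not spectral, is approximately similar to a normal operator.
We also determine the norm closure of the set of nilpotent elements of a II$_1$ factor.
It contains the circular operator and all s.o.t.-quasinilpotent operators.
\end{abstract}


\maketitle

\section{Introduction}

Jordan's theorem describes the similarity class of a complex matrix, and it also leads to a description of the closure of that class.
For a cyclic matrix, the closure consists of all matrices with the same characteristic polynomial.
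For an element $T$ of a II$_1$ factor $\M$, the natural substitute for the characteristic polynomial is the function $z\mapsto\Delta(T-z)$, where $\Delta$ is the Fuglede--Kadison determinant.
This function carries the same information as the Brown measure $\mu_T$.

An exact Jordan form is not available in $\M$.
Dykema and Krishnaswamy-Usha~\cite{DKU19} proved that $T$ is similar to a normal operator plus a commuting s.o.t.-quasinilpotent one just when the angles between its complementary Haagerup--Schultz projections have a positive lower bound.
(S.o.t.-quasinilpotent means that the Brown measure is $\delta_0$.)
They showed that this fails for the circular operator, and later for many other DT-operators~\cite{DKU20,DKU23}.
Nayak and Shekhawat~\cite{NS25} recover such a decomposition in finite type I algebras by allowing unbounded operators.
In type II$_1$, there are even quasinilpotent operators with no nontrivial invariant projection~\cite{O26}.

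In $B(\Hc)$, a classification becomes possible after passing to norm closures.
Apostol, Foia\c{s} and Voiculescu~\cite{AFV74} described the closure of the nilpotent operators, and Apostol, Fialkow, Herrero and Voiculescu~\cite{AFHV84} described closures of similarity orbits.
Their invariants come from Fredholm theory.
The subject of this paper is the corresponding pair of problems in a II$_1$ factor.

\begin{defi}
For $T\in\M$, let $\Sim(T)=\{ATA^{-1}\mid A\in\M\text{ invertible}\}$.
Two elements of $\M$ are {\em approximately similar} if their similarity orbits have the same norm closure.
\end{defi}

Our main result (Theorem~\ref{thm:main}) is that, {\em if $T\in\M$ has no eigenvalues, then an arbitrary $X\in\M$ lies in the norm closure of $\Sim(T)$ if and only if $\sigma(T)\subseteq\sigma(X)$ and}
\[
\Delta(T-z)\le\Delta(X-z)\quad\text{\em for all }z\in\C,\quad\text{\em with equality for }z\notin\sigma(X).
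\]
The hypothesis on $T$ holds on a dense $G_\delta$ subset of $\M$.
It holds whenever $\mu_T$ has no atoms, and also for every injective quasinilpotent operator.
No separability, amenability or embeddability assumption is made on $\M$.

Consequently (Corollary~\ref{cor:class}), two operators without eigenvalues are approximately similar if and only if they have the same spectrum and the same Brown measure.
We also find the range of this invariant (Proposition~\ref{prop:range}).
In particular, each of the non-spectral circular free Poisson operators of~\cite{DKU19} is approximately similar to a normal operator.

The same proof shows (Theorem~\ref{thm:nil}) that {\em $X\in\M$ is a norm limit of nilpotent elements of $\M$ if and only if $\Delta(X-z)\ge|z|$ for all $z$, with equality off $\sigma(X)$.}
Along the way we prove that operators of scalar type are norm dense in $\M$, with control of their spectra and Brown measures (Theorem~\ref{thm:scalar}).
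We do not describe the closure of an individual orbit $\Sim(T)$ when $T$ has eigenvalues.
Example~\ref{ex:eig} shows that further invariants appear in that case.

The closest earlier results known to us are the following.
Skoufranis~\cite{Sk13} studied normal limits of nilpotents in von Neumann algebras, with partial results in type II.
Haagerup showed (see~\cite{DS09}) that $\Sim(T)$ contains a bounded sequence converging in $*$-distribution to a normal operator with distribution $\mu_T$.
Convergence in $*$-distribution ignores corners of small trace, and most of our work goes into controlling such corners in norm.
We use ideas from Rota's model~\cite{R60}, from the nilpotent approximation of Apostol and Salinas~\cite{AS75}, and from the random regularization of Brown measure~\cite{Sn02}.

The paper is arranged as follows.
Section~\ref{sec:prelim} collects background.
Section~\ref{sec:normal} identifies the normal operators in the closure of an orbit.
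Section~\ref{sec:scalar} approximates an arbitrary operator by operators similar to normal ones.
Section~\ref{sec:main} combines these results and gives examples.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}
Throughout, $\M\subseteq B(\Hc)$ is a II$_1$ factor with tracial state $\tau$, and $\Nil$ is its set of nilpotent elements.
All similarities are implemented in $\M$, and closures of subsets of $\M$ are norm closures.
An operator is of {\em scalar type} if it is similar to a normal operator; see~\cite{DKU19} for the equivalence with Dunford's definition.
The hyperfinite II$_1$ factor $\Rc$ embeds unitally in every nonzero corner of $\M$.
We write $J_n$ for the upper triangular nilpotent Jordan block of size $n$.

The open disc with center $z$ and radius $r$ is $\D(z,r)$, and $\D=\D(0,1)$.
For compact $K\subseteq\C$, put $K^r=\{z\mid\dist(z,K)\le r\}$.
We fix smooth radial probability densities $\phi_r$ that are positive exactly on $\D(0,r)$.

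\subsection{Triangular operators}\label{subsec:tri}
Suppose $T$ is block upper triangular for a finite partition of $1$ into projections.
Conjugating by block scalar operators shows that the block diagonal part of $T$ belongs to $\overline{\Sim(T)}$.
If the diagonal blocks have disjoint spectra, it belongs to $\Sim(T)$, by Rosenblum's theorem on the equation $AZ-ZB=C$.

In a finite von Neumann algebra, one-sided invertibility implies invertibility, and injectivity is equivalent to having dense range.
Hence the diagonal blocks have spectra in $\sigma(T)$.
Likewise, if $T$ has no eigenvalues, then neither do $T^*$ and the diagonal blocks.

We call $T$ {\em finitely triangular} if it has such a form with scalar diagonal blocks.
Such an operator is algebraic.

\subsection{Brown measure and Haagerup--Schultz projections}
Write
\[
U_\mu(z)=\int\log|z-w|\,d\mu(w),
\]
so that $\nabla^2U_\mu=2\pi\mu$.
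Let $\M^\Delta\supseteq L^1(\M)$ be the set of affiliated operators $A$ with $\tau(\log^+|A|)<\infty$, and let $\Delta(A)=\exp\tau(\log|A|)$.
The following facts are from~\cite{B83} and Section~2 of~\cite{HS07}.

\begin{thm}\label{thm:brown}
The set $\M^\Delta$ is an algebra on which $\Delta$ is multiplicative, and it contains $A^{-1}$ whenever $\Delta(A)>0$.
Each $A\in\M^\Delta$ has a Brown measure $\mu_A$, the unique probability measure that integrates $\log^+|z|$ and satisfies $U_{\mu_A}(z)=\log\Delta(A-z)$ for all $z$.
The Brown measure of a block triangular operator is the trace-weighted average of those of its diagonal blocks.
For $T\in\M$, we have $\supp\mu_T\subseteq\sigma(T)$, and $\tau(f(T))=\int f\,d\mu_T$ for $f$ holomorphic near $\sigma(T)$.
For $A,B\in\M$, the function $w\mapsto\log\Delta(A+wB)$ is subharmonic or identically $-\infty$.
Finally, $\Delta$ is norm continuous on the invertible elements of $\M$.
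\end{thm}

In particular, every eigenvalue of $T$ is an atom of $\mu_T$.

\begin{lemma}\label{lem:det}
The function $\Delta$ is upper semicontinuous on $L^1(\M)$.
Moreover, suppose $A\in\M^\Delta$, $\Delta(A)>0$ and $Y=Yp\in\M$ for a nonzero projection $p$.
Then
\begin{equation}\label{eq:det}
\log\Delta(A+wY)=\log\Delta(A)+\tau(p)\int\log|1+w\lambda|\,dm(\lambda),
\end{equation}
where $m$ is the Brown measure of $pA^{-1}Y$ relative to $p\M p$.
\end{lemma}
\begin{proof}
For $A\in L^1(\M)$ we have $\Delta(A)=\inf\|AB\|_1/\Delta(B)$, the infimum being over invertible $B\in\M$.
Indeed, Jensen's inequality gives $\le$, and taking $B^{-1}$ to be $|A|$ truncated to $[1/n,n]$ gives $\ge$.
This proves upper semicontinuity.
For~\eqref{eq:det}, note that $1+wA^{-1}Y$ is block triangular with diagonal blocks $1-p$ and $p+wpA^{-1}Y$.
\end{proof}

We need the main theorem and Theorem~8.1 of~\cite{HS09}.

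\begin{thm}\label{thm:HS}
For $T\in\M$ there are $T$-invariant projections $P(T,B)\in\M$, increasing with the Borel set $B$, such that $\tau(P(T,B))=\mu_T(B)$ and, when this is nonzero, the restriction of $T$ to $P(T,B)$ has Brown measure $\mu_T|_B/\mu_T(B)$.
If $\mu_T$ is supported in $r\overline\D$, then $|T^n|^{1/n}$ converges strongly to an operator of norm at most $r$.
\end{thm}

\subsection{Balayage and transport}
\begin{defi}
For probability measures $\mu,\omega$ supported in a compact set $K$, we write $\mu\prec_K\omega$ if $U_\mu\le U_\omega$ on $\C$, with equality off $K$.
\end{defi}

This is the classical balayage order.
It is transitive and persists when $K$ is enlarged.
It implies $\mu*\phi_r\prec_{K^r}\omega*\phi_r$.
It also implies
\begin{equation}\label{eq:subh}
\int\psi\,d\mu\le\int\psi\,d\omega\qquad\text{for $\psi$ subharmonic near $K$.}
\end{equation}
For smooth $\psi$ the difference is $\frac1{2\pi}\int(U_\omega-U_\mu)\nabla^2\psi$, and the general case follows by mollifying.
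In particular, $\mu$ and $\omega$ agree on the clopen subsets of $K$.

For compactly supported probability measures, let $d_\infty(\alpha,\beta)$ be the least $r$ for which $\alpha$ and $\beta$ have a coupling supported in $\{|z-w|\le r\}$.
By Strassen's theorem~\cite{St65}, $d_\infty(\alpha,\beta)\le r$ if and only if $\alpha(E)\le\beta(E^r)$ for all compact $E$.

Every compactly supported positive measure of mass $\tau(p)$ is the distribution, with respect to $\tau$, of a normal element of $p\M p$.
The distance between the unitary orbits of two normal elements of $\M$ is at most the $d_\infty$-distance of their distributions.
This follows by discretizing, since projections of equal trace are equivalent.

\begin{lemma}\label{lem:transport}
Let $\alpha_n,\beta_n$ be probability measures on a fixed compact set, both converging weakly to $\alpha$.
Let $\rho>0$, and suppose all $\alpha_n-\beta_n$ are supported in a compact set $L\subseteq(\supp\alpha)^\rho$.
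Suppose that for each clopen $L'\subseteq L$ we have $\alpha_n(L')=\beta_n(L')$ for large $n$.
Then $d_\infty(\alpha_n,\beta_n)\le3\rho$ for large $n$.
\end{lemma}
\begin{proof}
Otherwise, along a subsequence, there are compact sets $E_n$ with $\alpha_n(E_n)>\beta_n(E_n^{3\rho})$ that converge in the Hausdorff metric to a set $E$.
In the limit, $\alpha(E)\ge\alpha\{z\mid\dist(z,E)<3\rho\}$.
So $\supp\alpha$ misses $\{0<\dist(\cdot,E)<3\rho\}$, and $L$ misses $\{\rho<\dist(\cdot,E)<2\rho\}$.
Thus $E'=E^{3\rho/2}$ meets $L$ in a clopen set, and $\alpha_n(E')=\beta_n(E')$ for large $n$.
But eventually $E_n\subseteq E'\subseteq E_n^{3\rho}$, a contradiction.
\end{proof}

\subsection{Other results that will be used}\label{subsec:tools}
\begin{enumerate}[(a)]
\item {\em Lin's theorem}~\cite{L97}, in the form proved by Friis and R{\o}rdam~\cite{FR96} for C$^*$-algebras of stable rank one, which include $\M$.
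If $(S_n)$ is a bounded sequence in $\M$ and $\|[S_n^*,S_n]\|\to0$, then $\|S_n-N_n\|\to0$ for some normal $N_n\in\M$.
\item {\em Popa's local quantization principle}~\cite[Theorem A.1.2]{P94}.
Given $x_1,\ldots,x_n\in\M$ and $\eps>0$, there is a nonzero projection $f\in\M$ with $\|fx_if-\tau(x_i)f\|_2\le\eps\|f\|_2$ for all $i$.
\item {\em Poletsky's theorem}~\cite{P91,BS92}.
Let $g$ be a bounded continuous real function on an open set $\Omega\subseteq\C$.
Let $\hat g(z)$ be the infimum of the mean values of $g\circ f$ on $\partial\D$, over all $f$ holomorphic near $\overline\D$ with $f(\overline\D)\subseteq\Omega$ and $f(0)=z$.
Then $\hat g$ is subharmonic on $\Omega$.
\item {\em Ekeland's principle}~\cite{E74}.
Let $F$ be an upper semicontinuous function from a Banach space to $[-\infty,\infty)$, bounded above and finite at $0$, and let $\eta>0$.
Then there is $x$ with $F(x)\ge F(0)$ and $F(x+y)\le F(x)+\eta\|y\|$ for all $y$.
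\item {\em The Efron--Stein inequality}~\cite[Theorem 3.1]{BLM13}.
The variance of a bounded function of finitely many independent random variables is at most the sum of its expected variances in each variable separately.
\end{enumerate}

\section{Normal operators in the closure of an orbit}\label{sec:normal}

In this section, $\Sc$ denotes either $\Nil$, or $\Sim(T)$ for an operator $T$ without eigenvalues.
All elements of $\Sc$ have the same spectrum $\Sigma$ and the same Brown measure $\mu$.
Both $\Sc$ and $\overline\Sc$ are invariant under similarity.

\begin{thm}\label{thm:normal}
If $N\in\M$ is normal, $\Sigma\subseteq\sigma(N)$ and $\mu\prec_{\sigma(N)}\mu_N$, then $N\in\overline\Sc$.
\end{thm}

We first allow the distribution of the normal operator to vary.

\begin{defi}
For compact $K\subseteq\C$, let $R(K)$ be the set of weak limits of sequences $\mu_{N_n}$, where $N_n\in\M$ is normal, $\sigma(N_n)\subseteq K$ and $\dist(N_n,\Sc)\to0$.
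\end{defi}

The set $R(K)$ is weakly closed.
More generally,
\begin{equation}\label{eq:Rclosed}
\omega_k\in R(K^{\delta_k}),\quad\delta_k\to0,\quad\omega_k\to\omega\qquad\Longrightarrow\qquad\omega\in R(K),
\end{equation}
since a normal operator with spectrum in $K^\delta$ is within $\delta$ of one with spectrum in $K$.

The next lemma converts tracial information into norm information.
It uses the gradient flow of $\|S\|_2^2$ along the orbit, familiar from Kempf--Ness theory, together with Bernstein's method for gradient estimates.

\begin{lemma}\label{lem:flow}
For $S_0\in\M$ and $t>0$ there is $S_t\in\Sim(S_0)$ such that $\|f(S_t)\|\le\|f(S_0)\|$ for every rational $f$ with poles off $\sigma(S_0)$, and
\[
\|[S_t^*,S_t]\|\le\frac{\|S_0\|}{\sqrt{2t}},\qquad\|S_t-S_0\|_2\le2t\|S_0\|\,\|[S_0^*,S_0]\|_2.
\]
\end{lemma}
\begin{proof}
Solve $S'=[H,S]$, where $H=[S^*,S]$.
While the solution exists, $S_t=g_tS_0g_t^{-1}$, where $g'=Hg$ and $g_0=1$.
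Put
\[
\Lc Y=-[S,[S^*,Y]]-[S^*,[S,Y]]=2SYS^*+2S^*YS-BY-YB,
\]
where $B=SS^*+S^*S$.
At each fixed time, $\Lc$ generates a semigroup of unital completely positive maps, by the Lie--Trotter formula.
Hence the evolution maps of the linear equation $Y'=\Lc Y$ are unital and completely positive, and so contractive.

The operator $Y=f(S)$ commutes with $S$, so the Jacobi identity gives $Y'=[H,Y]=\Lc Y$.
Thus $\|f(S_t)\|$ is nonincreasing.
Taking $f(z)=z$ shows that the solution exists for all $t\ge0$.
Also
\[
H'=[[S^*,H],S]+[S^*,[H,S]]=\Lc H.
\]
For any solution of $Y'=\Lc Y$, the Leibniz rule gives
\[
(Y^*Y)'=\Lc(Y^*Y)-2|[S,Y]|^2-2|[S^*,Y]|^2.
\]
Hence $(S^*S)'=\Lc(S^*S)-2H^2$ and $(H^2)'\le\Lc(H^2)$.
So $Z=S^*S+2tH^2$ satisfies $Z'\le\Lc Z$, and Duhamel's formula yields $Z_t\le\|S_0\|^2$.
This is the first estimate.
Since $\tau\circ\Lc=0$, the norm $\|H_t\|_2$ is nonincreasing, and integrating $S'=[H,S]$ gives the second.
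\end{proof}

\begin{prop}\label{prop:tracial}
Let $(S_n)$ be a bounded sequence in $\overline\Sc$ whose $*$-moments converge to those of a normal operator with distribution $\omega$.
Let $K$ be compact, and suppose $\limsup_n\|(S_n-z)^{-1}\|<\infty$ for each $z\notin K$.
Then $\omega\in R(K)$.
\end{prop}
\begin{proof}
Choose $t_n\to\infty$ with $t_n\|[S_n^*,S_n]\|_2\to0$, and apply Lemma~\ref{lem:flow} to $S_n$ at time $t_n$.
The new sequence satisfies the same hypotheses, and its self-commutators tend to $0$ in norm.
By Lin's theorem, it differs by a norm null sequence from a sequence of normal operators $N_n$.
Then $\mu_{N_n}\to\omega$, and $\liminf_n\dist(z,\sigma(N_n))>0$ for each $z\notin K$.
By compactness, for every $\delta>0$ we eventually have $\sigma(N_n)\subseteq K^\delta$.
Moving these spectra into $K$ finishes the proof.
\end{proof}

The absence of eigenvalues is used through the following lemma.

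\begin{lemma}\label{lem:cyclic}
If $Y\in\M$ has no eigenvalues and $k\ge1$, then there is a projection $e\in\M$ with $\tau(e)\le1/k$ such that the ranges of the $Y^je$, $j\ge0$, span a dense subspace.
\end{lemma}
\begin{proof}
Write $[e]$ for the least $Y$-invariant projection above $e$.
By Zorn's lemma there is a maximal projection $e$ with $k\tau(e)\le\tau([e])$.
Suppose $q=1-[e]\ne0$.
The operator $Y_1=qYq\in q\M q$ has no eigenvalues, so its powers are linearly independent.
Thus the scalar matrix $(\tau(Y_1^{*i}Y_1^j))_{0\le i,j<2k}$ is invertible.

By local quantization in $q\M q$, there is a nonzero projection $f\le q$ for which $(fY_1^{*i}Y_1^jf)_{i,j}\in M_{2k}(f\M f)$ is as close as we wish, in normalized $2$-norm, to a fixed invertible scalar matrix.
We may therefore assume its support has normalized trace at least $1/2$.
Then the ranges of the $Y_1^jf$ generate a subprojection of $q$ of trace at least $k\tau(f)$.
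So $\tau([e+f])\ge\tau([e])+k\tau(f)$, contradicting maximality.
\end{proof}

\begin{lemma}\label{lem:first}
For every $\delta>0$ there is an atomless $\alpha\in R(\Sigma^\delta)$ with $\alpha\prec_{\Sigma^\delta}\mu*\phi_\delta$.
\end{lemma}
\begin{proof}
We begin with a variant of Rota's construction.
Let $Y$ be an element of a II$_1$ factor, with no eigenvalues and with $\supp\mu_Y\subseteq\frac12\overline\D$.
By Theorem~\ref{thm:HS}, $Y^n\to0$ in measure.
Apply Lemma~\ref{lem:cyclic} to $Y^*$ to obtain $e$, and set
\[
G_n=\sum_{j=0}^{n-1}Y^{*j}eY^j+Y^{*n}Y^n+\frac1n,\qquad S_n=G_n^{1/2}YG_n^{-1/2}.
\]
Define $\iota:\Hc\to\Hc^{n+2}$ and an operator $\hat Y$ on $\Hc^{n+2}$ by
\begin{align*}
\iota\xi&=(e\xi,eY\xi,\ldots,eY^{n-1}\xi,Y^n\xi,n^{-1/2}\xi),\\
\hat Y(x_0,\ldots,x_{n-1},y,y')&=(x_1,\ldots,x_{n-1},ey,Yy,Yy').
\end{align*}
Then $\iota^*\iota=G_n$ and $\iota Y=\hat Y\iota$, so the isometry $\iota G_n^{-1/2}$ intertwines $S_n$ with $\hat Y$.
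The operator $\hat Y$ is block triangular, with a contraction and two copies of $Y$ on the diagonal and one contractive off-diagonal block.
Hence $\|S_n\|$ is bounded independently of $n$ and $k$, and so is $\|(S_n-z)^{-1}\|$ for each $z\notin\overline\D\cup\sigma(Y)$.

Next, $G_n-Y^*G_nY=e+R_n$, where $R_n\to0$ in measure.
For $n\ge n_0$ we have $G_n\ge\sum_{j<n_0}Y^{*j}eY^j$, and the trace of the kernel of this sum tends to $0$ as $n_0\to\infty$.
So $(G_n^{-1/2})$ is bounded in measure.
In the identity
\[
1-S_n^*S_n=G_n^{-1/2}eG_n^{-1/2}+G_n^{-1/2}R_nG_n^{-1/2},
\]
the first term is a contraction whose support has trace at most $1/k$.
The second is bounded in norm and tends to $0$ in measure.
Thus $\limsup_n\|1-S_n^*S_n\|_2^2\le1/k$.

Letting $k\to\infty$, we obtain a sequence in $\Sim(Y)$ that has the above norm and resolvent bounds and is asymptotically unitary in $2$-norm.
The trace of the $j$th power of each term is $\int w^j\,d\mu_Y(w)$.
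So the sequence converges in $*$-moments to a unitary whose distribution is the $\mu_Y$-average of the harmonic measures of $\D$.

Now choose $r>0$ with $\log2r\le U_{\phi_\delta}(0)$; in particular $r<\delta$.
Suppose $\Sc=\Sim(T)$.
Partition $\supp\mu$, up to a null set, into finitely many Borel sets $E_j\subseteq\D(c_j,r/2)$ of positive measure, with $c_j\in\supp\mu$.
The projections $P(T,E_1\cup\cdots\cup E_j)$ make $T$ block triangular, and the $j$th diagonal block $T_j$ has Brown measure $\mu|_{E_j}/\mu(E_j)$.
By Section~\ref{subsec:tri}, $\bigoplus_jT_j\in\overline\Sc$ and the above construction applies to each $(T_j-c_j)/r$.
Proposition~\ref{prop:tracial} gives
\[
\alpha:=\int h_w\,d\mu(w)\in R(\Sigma^\delta),
\]
where $h_w$, for $w\in E_j$, is harmonic measure of $\D(c_j,r)$ at $w$.
If $\Sc=\Nil$, the same holds with the single disc $\D(0,r)$, by Proposition~\ref{prop:tracial} applied to $rJ_n\in M_n(\C)\subseteq\M$.

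Clearly $\alpha$ is atomless.
For $w\in E_j$, we have $U_{h_w}(z)=\log|z-w|$ outside $\overline{\D(c_j,r)}$, and $U_{h_w}(z)\le\log2r$ on this closed disc.
The function $U_{\phi_\delta}(x)$ is at least $\max(\log|x|,U_{\phi_\delta}(0))$, and it equals $\log|x|$ for $|x|\ge\delta$.
So $U_{h_w}(z)\le U_{\phi_\delta}(z-w)$, with equality off $\Sigma^\delta$.
Integrating in $w$ completes the proof.
\end{proof}

\begin{lemma}\label{lem:sweep}
Let $\alpha\in R(K)$ be atomless, and let $\alpha\prec_{K_0}\omega$, where $K_0$ is contained in the interior $\Omega$ of $K$.
Then $\omega\in R(K)$.
\end{lemma}
\begin{proof}
For a polynomial $f$, let $\nu_f$ be the image under $f$ of normalized arc length on $\partial\D$.
Let $\Bc$ be the convex set of finite sums $\sum_k\alpha_k*\nu_{f_k}$, where $\alpha_k\ge0$, $\sum_k\alpha_k=\alpha$, and the polynomials $f_k$ satisfy $f_k(0)=0$ and $\supp\alpha_k+f_k(\overline\D)\subseteq K$.

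We first show that $\omega$ is in the weak closure of $\Bc$.
Let $g\in C(K)$ be real.
Enumerate the polynomials with Gaussian rational coefficients that vanish at $0$ as $f_1=0,f_2,\ldots$.
For $z\in\Omega$, put $g_k(z)=\int g(z+x)\,d\nu_{f_k}(x)$ if $z+f_k(\overline\D)\subseteq\Omega$, and $g_k(z)=\infty$ otherwise.
Then $\min_{k\le n}g_k$ decreases to Poletsky's subharmonic function $\hat g\le g$.
Splitting $\alpha$ according to the index attaining the minimum, and using~\eqref{eq:subh}, we get
\[
\inf_{\beta\in\Bc}\int g\,d\beta\le\int\hat g\,d\alpha\le\int\hat g\,d\omega\le\int g\,d\omega.
\]
The assertion follows from the Hahn--Banach theorem.

It remains to show that each $\beta=\sum_k\alpha_k*\nu_{f_k}\in\Bc$ belongs to $R(K)$.
Take a normal operator $\bigoplus_kN_k\in\Rc$ with $N_k$ of distribution $\alpha_k$, and put
\[
Z_n=\bigoplus_k\big(N_k\otimes1+1\otimes f_k(J_n)\big)\in\Rc\otimes M_n(\C)\cong\Rc.
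\]
These converge in $*$-moments to a normal operator with distribution $\beta$.
By von Neumann's inequality they are bounded, and $\|(Z_n-z)^{-1}\|\le1/\dist(z,K)$ for $z\notin K$.

Fix $n\ge2$.
We claim there are a normal $N\in\Rc$ of distribution $\alpha$ and an invertible $A\in\Rc$ with $\|ANA^{-1}-Z_n\|<1/n$.
Cut each $\alpha_k$ into pieces whose supports have diameter less than $1/(2n)$.
Since $\alpha$ is atomless, there is a direction in which all lines are null.
Cut each piece, by lines in this direction, into $2n$ strips of equal mass, and group the odd and the even strips separately.
We are reduced to a summand of $Z_n$ for which the distribution of $N_k$ is the average of $n$ measures of equal mass with disjoint supports, all in one set of diameter less than $1/(2n)$.
Take normal operators $D_1,\ldots,D_n$ with these distributions.
Then $\diag(D_1,\ldots,D_n)+1\otimes f_k(J_n)$ is within $1/n$ of the summand, and it is similar to its diagonal by Section~\ref{subsec:tri}.
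This proves the claim.

Let $\eta>0$.
Partition $K$ into finitely many Borel sets of diameter less than $\eta$ with $\alpha$-null relative boundaries, and let $s:K\to K$ collapse each set to one of its points.
Since $\alpha\in R(K)$, there are $S\in\Sc$ and a normal $N'$ with $\sigma(N')\subseteq K$ and $\|S-N'\|<\eta$, such that $\mu_{N'}(E)\ge(1-\frac1n)\alpha(E)$ for each set $E$ of the partition.
Then $s(N')=\pi(s(N))\oplus N''$, where $\pi$ is a unital embedding of $\Rc$ into a corner of trace $1-\frac1n$ and $N''$ is normal with spectrum in $K$.
So $\|S-\pi(N)\oplus N''\|\le3\eta$.

If $\eta$ is small enough, conjugating $S$ by $\pi(A)\oplus1$ gives an element of $\Sc$ within $2/n$ of $\pi(Z_n)\oplus N''$.
As $n\to\infty$, these elements satisfy the hypotheses of Proposition~\ref{prop:tracial}, and so $\beta\in R(K)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:normal}]
Let $\omega=\mu_N$ and $K=\sigma(N)=\supp\omega$.
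For $\delta>0$, the measure $\alpha$ of Lemma~\ref{lem:first} satisfies $\alpha\prec_{K^\delta}\mu*\phi_\delta\prec_{K^\delta}\omega*\phi_\delta$.
Lemma~\ref{lem:sweep} gives $\omega*\phi_\delta\in R(K^{2\delta})$, and~\eqref{eq:Rclosed} gives $\omega\in R(K)$.

Choose $S_n\in\Sc$ and normal $N_n$ with $\sigma(N_n)\subseteq K$, $\|S_n-N_n\|\to0$ and $\mu_{N_n}\to\omega$.
If $K'\subseteq K$ is clopen, the difference of the Riesz idempotents of $S_n$ and $N_n$ for $K'$ tends to $0$ in norm.
For large $n$ these idempotents are therefore similar, and $\mu_{N_n}(K')=\mu(K')=\omega(K')$.
Lemma~\ref{lem:transport}, with $L=K$ and arbitrary $\rho>0$, now gives $d_\infty(\mu_{N_n},\omega)\to0$.
So suitable unitary conjugates of the $S_n$ converge to $N$.
\end{proof}

\section{Approximation by operators of scalar type}\label{sec:scalar}

The goal of this section is the following theorem.

\begin{thm}\label{thm:scalar}
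Every $X\in\M$ is a norm limit of scalar type operators $X'\in\M$ that have absolutely continuous Brown measures and satisfy
\[
\sigma(X)\subseteq\sigma(X'),\qquad\mu_X\prec_{\sigma(X')}\mu_{X'}.
\]
\end{thm}

We start by clearing the spectrum from a grid.
This is done by nearly maximizing an average of log-determinants.

\begin{prop}\label{prop:tri}
For every $X\in\M$ there are finitely triangular $X_n\in\M$ with $\|X_n-X\|\to0$ and $\mu_{X_n}\to\mu_X$ weakly.
\end{prop}
\begin{proof}
Let $Q$ be a closed square containing $\D(0,\|X\|+2)$, and let $\Gamma$ be a grid dividing $Q$ into squares of side $h$.
Let $\nu$ be the average of normalized area on $Q$ and normalized length on $\Gamma$.
There is $c\in(0,1)$ with $\nu(\D(z,r))\ge cr$ for $z\in\Gamma$ and $0<r<h$.
For $S\in L^1(\M)$ put
\[
\Phi(S)=\int\log\Delta(S-z)\,d\nu(z).
\]
By Lemma~\ref{lem:det} and Fatou's lemma, $\Phi$ is upper semicontinuous.
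Also, $\Phi(X)=\int U_\nu\,d\mu_X$ is finite, because $U_\nu$ is locally bounded.

Fix $0<\eps<1/3$.
Define $F(B)=\Phi(X+B)-\eps^{-2}\|B\|_2^2$ on $L^1(\M)$, with $F=-\infty$ off $L^2(\M)$.
This function is upper semicontinuous, and it is bounded above since $\Delta(A)\le\|A\|_2$.
Apply Ekeland's principle with $\eta=c/24$ to obtain $B$, and put $S=X+B$.
Then $\Phi(S)\ge\Phi(X)$, so $\Delta(S-z)>0$ for $\nu$-almost every $z$.

Let $p\ne0$ be a projection and $Y=Yp\in\M$ a contraction.
Let $m_z^Y$ be the Brown measure of $p(S-z)^{-1}Y$ relative to $p\M p$.
By~\eqref{eq:det}, the inequality $F(B+wY)\le F(B)+\eta\|wY\|_1$ gives
\begin{equation}\label{eq:var}
\iint\log|1+w\lambda|\,dm_z^Y(\lambda)\,d\nu(z)\le\frac{2\operatorname{Re}(w\tau(B^*Y))}{\eps^2\tau(p)}+\frac{|w|^2}{\eps^2}+\eta|w|.
\end{equation}
We will average this over circles in $w$.
Fubini's theorem applies because $\log\Delta(S+wY-z)$ is upper semicontinuous in $(w,z)$ and $\log\Delta(S-z)$ is $\nu$-integrable.

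First we show $\|B\|\le3\eps$.
Otherwise $p=1_{[3\eps,\infty)}(|B|)\ne0$.
Write $B=V|B|$ and take $Y=-Vp$, so that $\tau(B^*Y)\le-3\eps\tau(p)$.
On the circle $|w-2\eps|=\eps$, the mean of $\log|1+w\lambda|$ is
\[
\log\max(|1+2\eps\lambda|,|\eps\lambda|)\ge-\log3.
\]
Thus~\eqref{eq:var} yields $-\log3\le-12+5+3\eta\eps$, which is false.

Next we show $\sigma(S)\cap\Gamma=\emptyset$.
Suppose $z_0$ is in the intersection.
Since $\M$ is finite, $p=1_{[0,r]}(|S-z_0|)\ne0$ for all $r>0$.
Take $Y_1=p$ and $Y_2=(S-z_0)p/r$.
The resolvent identity shows that $m_z^{Y_2}$ is the image of $m_z^{Y_1}$ under $\lambda\mapsto(1+(z-z_0)\lambda)/r$.
Average~\eqref{eq:var} over $|w|=6r$ for $Y_1$ and for $Y_2$, and add.
This gives
\[
\iint\Big(\log^+|6r\lambda|+\log^+|6(1+(z-z_0)\lambda)|\Big)\,dm_z^{Y_1}(\lambda)\,d\nu(z)\le\frac{72r^2}{\eps^2}+12\eta r.
\]
If $|z-z_0|<r$, then one of $|r\lambda|$ and $|1+(z-z_0)\lambda|$ is at least $1/2$, so the integrand exceeds $1$.
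Hence $cr\le72r^2/\eps^2+cr/2$, which fails for small $r$.

Write $S=S_\eps$ and let $\eps\to0$.
The functions $\log\Delta(S_\eps-z)$ are uniformly bounded above on $Q$, their upper limit is at most $\log\Delta(X-z)$, and their $\nu$-integrals are at least $\Phi(X)$.
So they converge to $\log\Delta(X-z)$ in $L^1(\nu)$.
Taking Laplacians gives $\mu_{S_\eps}\to\mu_X$.

The Riesz idempotents of $S_\eps$ give a block triangular form in which each diagonal block is $\zeta+Y$, with $\zeta$ the center of a square and $Y$ of spectral radius less than $h$.
We treat these blocks as in~\cite{AS75}.
The operator $A=(\sum_{k\ge0}h^{-2k}Y^{*k}Y^k)^{1/2}\ge1$ satisfies $\|AYA^{-1}\|\le h$.
Its finitely many nonzero spectral projections $e_j=1_{[2^j,2^{j+1})}(A)$ therefore satisfy $\|e_iYe_j\|\le2^{j+1-i}h$.
Summing over diagonals gives $\|\sum_{i\ge j}e_iYe_j\|\le4h$, and removing this sum leaves a strictly triangular operator.

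So $S_\eps$ is within $4h$ of a finitely triangular operator, whose Brown measure is within $d_\infty$-distance $h$ of $\mu_{S_\eps}$.
Choosing first $h$ and then $\eps$ small proves the proposition.
\end{proof}

It is easy to replace the scalars on the diagonal of a finitely triangular operator by normal operators.
However, when the spectra of these touch, the result need not be of scalar type.
The next lemma overcomes this by placing the touching parts on orthogonal invariant subspaces.

\begin{lemma}\label{lem:fill}
Let $X\in\M$ be finitely triangular, and let $\omega$ be a compactly supported, absolutely continuous probability measure with $d_\infty(\mu_X,\omega)<\rho$.
Then there is a scalar type $X'\in\M$ with $\mu_{X'}=\omega$ and $\|X'-X\|\le3\rho$.
\end{lemma}
\begin{proof}
Take a fine square grid.
A coupling of $\mu_X$ and $\omega$ distributes the trace of each diagonal block of $X$ among the squares.
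Subdivide the blocks accordingly, and subdivide the squares by vertical lines.
We obtain a triangular form with nonzero diagonal projections $q_1,\ldots,q_m$ and scalars $\zeta_j$, and disjoint open rectangles $E_j\subseteq\D(\zeta_j,\rho)$ of diameter less than $\rho$, with $\omega(E_j)=\tau(q_j)$.

Replace each $\zeta_j$ by a point $z_j\in E_j\cap\supp\omega$.
The resulting operator $Y$ satisfies $\|Y-X\|\le\rho$.
Since the $z_j$ are distinct, $Y=\sum_jz_jP_j$, where the $P_j$ are its Riesz idempotents.
The range projection $h_j$ of $P_j$ has trace $\omega(E_j)$.

Choose $r>0$ with $\D(z_j,r)\subseteq E_j$ for all $j$ and $r\sum_j\|P_j\|\le\rho$.
Partition $E_j$ into four sets: a disc $D_j=\D(z_j,r')$ with $r'<r$, the annulus $A_j=\D(z_j,r)\setminus D_j$, a compact set $C_j\subseteq E_j\setminus\D(z_j,r)$, and the remainder $B_j$.
Taking $r'$ close to $r$ and the $C_j$ large, we arrange that
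\[
\sum_j\omega(A_j\cup B_j)\le\min_j\omega(D_j).
\]

Using this and the inequality $\tau(h\wedge(1-p))\ge\tau(h)-\tau(p)$, we can successively choose projections $a_j,b_j\le h_j$ of traces $\omega(A_j),\omega(B_j)$, all $2m$ of which are mutually orthogonal.
For the same reason, there are $c_j\le h_j$ of trace $\omega(C_j)$ that are orthogonal to every $a_k$ and $b_k$.
Put $d_j=h_j-a_j-b_j-c_j$; this has trace $\omega(D_j)$.

The projection $c=\bigvee_jc_j$ is $Y$-invariant.
The restriction of $Y$ to it is triangular, with the scalar $z_j$ on the diagonal projection
\[
c_j'=(c_1\vee\cdots\vee c_j)-(c_1\vee\cdots\vee c_{j-1}),\qquad\tau(c_j')=\omega(C_j).
\]
Choose normal operators $N_j^A,N_j^B,N_j^C,N_j^D$ in the corners of $a_j,b_j,c_j',d_j$, whose distributions are the restrictions of $\omega$ to $A_j,B_j,C_j,D_j$, respectively.
Define
\begin{multline*}
X'=Y+\sum_j(N_j^B-z_jb_j)+\sum_j(N_j^C-z_jc_j')\\
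+\sum_j\big(N_j^A+N_j^D-z_j(a_j+d_j)\big)P_j.
\end{multline*}
The first two sums together form an orthogonal direct sum of norm at most $\rho$.
The third has norm at most $r\sum_j\|P_j\|\le\rho$.
So $\|X'-X\|\le3\rho$.

The space $\Hc$ is the topological direct sum of the subspaces $a_j\Hc$, $b_j\Hc$, $d_j\Hc$ and $c\Hc$.
By the orthogonality relations, $X'$ acts as $N_j^A$ on $a_j\Hc$ and as $N_j^B$ on $b_j\Hc$.
On $c\Hc$ it acts as a block triangular operator $X_C$ with diagonal blocks $N_j^C$.
On $d_j\Hc$ it acts as $N_j^D$ modulo $c\Hc+\sum_kb_k\Hc$.
Hence $X'$ is similar in $\M$ to
\[
\Big(\bigoplus_jN_j^A\Big)\oplus\begin{pmatrix}\big(\bigoplus_jN_j^B\big)\oplus X_C&*\\0&\bigoplus_jN_j^D\end{pmatrix}.
\]
The lower right entry has spectrum inside $\bigcup_j\D(z_j,r)$, and the upper left entry has spectrum outside this set.
So the entry $*$ can be removed by a similarity.
Finally, $X_C$ is similar to $\bigoplus_jN_j^C$, because the $C_j$ are disjoint compact sets.
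Thus $X'$ is similar to a normal operator with distribution $\omega$.
\end{proof}

A further difficulty is that $\sigma(X)$ may be much larger than $\supp\mu_X$.
We deal with the extra spectrum by a perturbation that strictly increases the determinant there.

\begin{lemma}\label{lem:random}
Let $X\in\M$ and $\delta>0$, and put $K=\sigma(X)^\delta$.
There are finitely triangular $X_n\in\M$ with $\|X_n-X\|\le\delta$, whose Brown measures $\mu_n$ converge weakly to a measure $\omega$, such that:
\begin{enumerate}[(i)]
\item each $\mu_n$ is supported in $K$ and agrees with $\mu_X$ on the clopen subsets of $K$;
\item $\sigma(X)\subseteq(\supp\mu_n)^\delta$ for every $n$;
\item $\mu_X\prec_K\omega$;
\item $\sigma(X)\subseteq Z^\delta$, where $Z=\supp\omega\cup\supp u$ and $u=U_\omega-U_{\mu_X}\in L^1(\C)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Choose $0<\eps_0\le\delta$ with $\eps_0\|(X-z)^{-1}\|<1$ for all $z\notin K$.
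Every operator within $\eps_0$ of $X$ has spectrum in $K$.
Its Brown measure satisfies~(i), by continuity of the Riesz idempotents along a line segment.

Choose $z_1,\ldots,z_m\in\sigma(X)$ so that the discs $\D(z_i,\delta/2)$ cover $\sigma(X)$, and put $\eps=\eps_0/(6m^2)$.
Write $X-z_i=V_i|X-z_i|$ with $V_i$ unitary, and let $p_i=1_{[0,\eps/3]}(|X-z_i|)\ne0$.
Given $n$, split $p_i$ into projections $e_{i1},\ldots,e_{in}$ of equal trace.
Let the $w_{ik}$ be independent and uniformly distributed on $\partial\D$, and put
\[
W_i=\sum_kw_{ik}e_{ik},\qquad X_w=X+\eps\sum_iV_iW_i,\qquad\omega^{(n)}=\mathbb E\,\mu_{X_w}.
\]
Passing to a subsequence, we may assume $\omega^{(n)}\to\omega$ weakly.

The law of $w$ is unchanged if some of the $W_i$ are multiplied by a common unimodular scalar.
By subharmonicity in that scalar, deleting the corresponding terms from $X_w$ cannot increase $U_{\omega^{(n)}}(z)=\mathbb E\log\Delta(X_w-z)$.
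Deleting all terms gives $U_{\omega^{(n)}}\ge U_{\mu_X}$.
Off $K$ there is equality, since by~\eqref{eq:det} and the choice of $\eps_0$ the dependence on the scalar is harmonic there.
Potentials are upper semicontinuous under weak convergence, and continuous at points off $K$.
This proves~(iii).

Now delete all terms but the $i$th.
The operator $|X-z_i|+\eps W_i$ agrees with $|X-z_i|$ on $1-p_i$.
On $p_i$ it is bounded below by $2\eps/3$, whereas $|X-z_i|\le\eps/3$ there.
Consequently
\[
U_\omega(z_i)\ge U_{\mu_X}(z_i)+\tau(p_i)\log2.
\]
Off $Z$ the two potentials are finite and equal.
Hence $z_i\in Z$, which proves~(iv).

Next we show that $\mu_{X_w}$ concentrates near its mean.
For $\psi\in C_c^\infty(\C)$,
\[
\int\psi\,d\mu_{X_w}=\frac1{2\pi}\int\nabla^2\psi(z)\log\Delta(X_w-z)\,d^2z.
\]
Fix all variables except $w_{ik}$.
For every $\lambda$, the variance of $\log|1+w_{ik}\lambda|$ is at most $\pi^2/12<1$, as its Fourier series shows.
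By~\eqref{eq:det} and Minkowski's inequality, the standard deviation of $\log\Delta(X_w-z)$ in $w_{ik}$ is at most $\tau(e_{ik})\le1/n$, for almost every $z$.
Minkowski's inequality and the Efron--Stein inequality now show that $\int\psi\,d\mu_{X_w}$ has variance $O(m/n)$.
So we can select values of $w$, depending on $n$, for which $\mu_{X_w}\to\omega$.
By Proposition~\ref{prop:tri}, there are finitely triangular $Y_n$ with $\|Y_n-X\|\le2m\eps$ and $\mu_{Y_n}\to\omega$.

It remains to arrange~(ii).
Let $d$ be the degree of a polynomial annihilating $Y_n$.
Choose mutually orthogonal projections $f_i\le p_i$ of a small common trace $s>0$, and put $Y_n'=Y_n-\sum_i(Y_n-z_i)f_i$.
Then $\|Y_n'-X\|\le5m^2\eps$, and each $z_i$ is an eigenvalue of $Y_n'$.
The $Y_n$-invariant projection generated by the $f_i$ has trace at most $dms$.
It is also invariant for $Y_n'$, and the two operators have the same compression to its complement.
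Taking $s\le1/(dmn)$, we get $\mu_{Y_n'}\to\omega$.
A final application of Proposition~\ref{prop:tri} to $Y_n'$ gives a finitely triangular $X_n$, within $\eps_0$ of $X$, such that $\mu_n\to\omega$ and $\mu_n$ charges every $\D(z_i,\delta/2)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:scalar}]
Fix $\delta>0$ and keep the notation of Lemma~\ref{lem:random}.
Put $\rho=4\delta$, $\phi=\phi_\rho$ and $t(z)=\dist(z,Z)$.
Note that $Z\subseteq K\subseteq Z^{\rho/2}$, and that $\supp\mu_X\subseteq Z$ since $\mu_X=\omega-\frac1{2\pi}\nabla^2u$.
We will move $\mu_n$ a short $d_\infty$-distance to obtain a measure that dominates $\mu_X$ exactly.

We need two observations.
The first is that $\partial Z\subseteq\supp\omega$.
Indeed, suppose a disc about a point of $\partial Z$ misses $\supp\omega$.
On this disc $u$ is superharmonic and nonnegative, and it vanishes on a nonempty open set.
So $u$ vanishes on the disc, which then misses $Z$, a contradiction.
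It follows that $\omega*\phi$ has positive density on $\{0<t<\rho\}$.

The second concerns the lower semicontinuous function
\[
v=U_{\omega*\phi}-U_{\mu_X}=u*\phi+(U_{\mu_X}*\phi-U_{\mu_X}).
\]
Both terms are nonnegative and vanish on $\{t\ge\rho\}$.
The first is positive at $z$ if $\D(z,\rho)$ meets $\supp u$, and the second is positive if it meets $\supp\mu_X$.
These two supports cover $Z$.
Hence $v$ has a positive lower bound on $Z^{3\rho/4}$.

Choose a smooth function $\chi$ that equals $1$ on $Z^{\rho/2}$ and is supported in $Z^{3\rho/4}$.
The smooth functions $g_n=U_{(\mu_n-\omega)*\phi}$ tend to $0$ locally uniformly, together with all their derivatives.
Define
\[
\omega_n=\omega*\phi+\frac1{2\pi}\nabla^2(\chi g_n).
\]
This has a smooth density and total mass $1$.
On $\{t<\rho/2\}$ it equals $\mu_n*\phi$, whose density is positive there by~(ii).
On the compact set $\{\rho/2\le t\le3\rho/4\}$ its density is positive for large $n$, by the first observation.
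Elsewhere it equals $\omega*\phi$.
So, for large $n$, $\omega_n$ is a probability measure with support $Z^\rho$.
Moreover, $U_{\omega_n}-U_{\mu_X}=v+\chi g_n$, and the second observation gives, for large $n$,
\begin{equation}\label{eq:dom}
\mu_X\prec_{Z^\rho}\omega_n,\qquad\sigma(X)\subseteq Z^\rho=\supp\omega_n.
\end{equation}

We now compare $\omega_n$ with $\mu_n*\phi$.
Both converge weakly to $\omega*\phi$.
Their difference is $\frac1{2\pi}\nabla^2((\chi-1)g_n)$, which is supported in
\[
L=\{\rho/2\le t\le2\rho\}\subseteq(\supp(\omega*\phi))^{2\rho}.
\]
Let $L'\subseteq L$ be clopen.
Choose a bounded open set that meets $L$ exactly in $L'$ and whose boundary consists of finitely many smooth Jordan curves disjoint from $L$.
Each curve lies in $\{t<\rho/2\}$ or in $\{t>2\rho\}$.
Near a curve of the first kind, $(\chi-1)g_n$ vanishes.
Near a curve of the second kind it equals $-g_n$.
Such a curve is at distance greater than $\rho$ from $K$, so it encloses a clopen subset $K'$ of $K$, and the flux of $g_n$ through it is $2\pi(\mu_n-\omega)(K')$.
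This is zero by~(i) and~(iii).
By Green's formula, $\omega_n(L')=(\mu_n*\phi)(L')$.

Lemma~\ref{lem:transport} gives $d_\infty(\omega_n,\mu_n*\phi)\le6\rho$ for large $n$, so $d_\infty(\omega_n,\mu_n)<8\rho$.
By Lemma~\ref{lem:fill}, there is a scalar type operator $X'$ with $\mu_{X'}=\omega_n$ and $\|X'-X\|\le24\rho+\delta=97\delta$.
Its spectrum is $\supp\omega_n$, so~\eqref{eq:dom} finishes the proof.
\end{proof}

\section{Closures of similarity orbits and limits of nilpotents}\label{sec:main}

\begin{thm}\label{thm:main}
Let $\M$ be a {\rm II}$_1$ factor and let $T\in\M$ have no eigenvalues.
Then $X\in\M$ belongs to the norm closure of $\Sim(T)$ if and only if:
\begin{enumerate}[(a)]
\item $\sigma(T)\subseteq\sigma(X)$;
\item $\Delta(T-z)\le\Delta(X-z)$ for all $z\in\C$, with equality for $z\notin\sigma(X)$.
\end{enumerate}
\end{thm}
\begin{proof}
The conditions are necessary for every $T$.
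Indeed, the invertible group is open, and $\Delta$ is similarity invariant, upper semicontinuous, and continuous at invertible elements.

Conversely, (a) and (b) give $\mu_T\prec_{\sigma(X)}\mu_X$.
Let $X'$ be one of the approximants in Theorem~\ref{thm:scalar}, and let $N$ be a normal operator similar to $X'$.
Then $\sigma(T)\subseteq\sigma(N)$ and, by transitivity, $\mu_T\prec_{\sigma(N)}\mu_N$.
By Theorem~\ref{thm:normal}, $N\in\overline{\Sim(T)}$.
Hence $X'\in\overline{\Sim(T)}$, and so $X\in\overline{\Sim(T)}$.
\end{proof}

\begin{thm}\label{thm:nil}
An element $X$ of a {\rm II}$_1$ factor $\M$ is a norm limit of nilpotent elements of $\M$ if and only if $\Delta(X-z)\ge|z|$ for all $z\in\C$, with equality for $z\notin\sigma(X)$.
In particular, every s.o.t.-quasinilpotent element of $\M$ is a norm limit of nilpotents.
\end{thm}
\begin{proof}
The condition forces $0\in\sigma(X)$, since invertible elements have nonzero determinant.
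So it says that $\delta_0\prec_{\sigma(X)}\mu_X$.
Now repeat the preceding proof, using Theorem~\ref{thm:normal} with $\Sc=\Nil$.
If $X$ is s.o.t.-quasinilpotent, then $\Delta(X-z)=|z|$ for all $z$.
\end{proof}

The trace of the kernel projection is upper semicontinuous in norm.
Hence the operators without eigenvalues form a $G_\delta$ subset of $\M$, and this set is dense by Theorem~\ref{thm:scalar}.

\begin{cor}\label{cor:class}
Two elements of $\M$ without eigenvalues are approximately similar if and only if they have the same spectrum and the same Brown measure.
An element $T$ without eigenvalues is approximately similar to a normal operator if and only if $\mu_T$ is atomless and $\supp\mu_T=\sigma(T)$.
\end{cor}
\begin{proof}
The first assertion follows by applying Theorem~\ref{thm:main} in both directions, and it gives sufficiency in the second.
Conversely, suppose $T$ is approximately similar to a normal operator $N$.
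Since (a) and (b) are always necessary, $\sigma(N)=\sigma(T)$ and $\mu_N=\mu_T$.
An atom of $\mu_N$ would be an eigenvalue of $N$, and hence of $T$, by upper semicontinuity of the trace of the kernel.
\end{proof}

The classification is completed by finding the range of the invariant.

\begin{prop}\label{prop:range}
Let $\mu$ be a probability measure on a compact set $K\subseteq\C$.
There is $T\in\M$ without eigenvalues such that $\sigma(T)=K$ and $\mu_T=\mu$ if and only if $\mu$ charges every nonempty clopen subset of $K$.
\end{prop}
\begin{proof}
Necessity holds because a nonzero Riesz idempotent has positive trace.

For sufficiency, let $(y_k)$ visit each point of a countable dense subset of $K$ infinitely often.
Let $\Omega_k$ be the component of $\{\dist(\cdot,K)<1/k\}$ containing $y_k$.
It meets $K$ in a clopen set, so it contains a point $w_k\in\supp\mu$.
As $\Omega_k$ is open and connected, there is a polynomial $f_k$ with $f_k(0)=0$, $w_k+f_k(\overline\D)\subseteq\Omega_k$ and $y_k\in w_k+f_k(\D)$.
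Choose a nonzero measure $0\le\mu_k\le2^{-k}\mu$, supported in $\D(w_k,1/k)$, with $\supp\mu_k+f_k(\overline\D)\subseteq\Omega_k$.
Put $\mu_0=\mu-\sum_{k\ge1}\mu_k$, and in $\Rc$ form
\[
Z=N_0\oplus\bigoplus_{k\ge1}\big(N_k\otimes1+1\otimes f_k(J_{n_k})\big),
\]
where $N_0$ and the $N_k\otimes1$ are normal with distributions $\mu_0$ and $\mu_k$.
Take $n_k$ so large that the $k$th summand minus $y_k$ maps some unit vector to a vector of norm at most $2/k$.
Then $\mu_Z=\mu$ and $K\subseteq\sigma(Z)$.
For $z\notin K$, each summand minus $z$ is invertible, and von Neumann's inequality bounds the inverses uniformly for large $k$.
So $\sigma(Z)=K$.

Finally, let $Q\in\Rc$ be injective and quasinilpotent.
One may take an irrational rotation weighted by a continuous function that is positive almost everywhere and has logarithmic integral $-\infty$; this is quasinilpotent by unique ergodicity.
Put $T=Z\otimes1+1\otimes Q\in\Rc\,\overline\otimes\,\Rc\subseteq\M$.
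As a commuting quasinilpotent perturbation of $Z\otimes1$, it has spectrum $K$.
It is a direct integral of finite triangular matrices with diagonal entries $\lambda+Q$, where $\lambda$ has distribution $\mu$.
So it has Brown measure $\mu$ and no eigenvalues.
\end{proof}

\begin{example}
A $\mathrm{DT}(\mu,c)$ operator has Brown measure $\mu$ and spectrum $\supp\mu$, by~\cite{DH04}.
If $\mu$ is atomless, it is therefore approximately similar to a normal operator, in every II$_1$ factor containing it.
This applies to all circular free Poisson operators, none of which is spectral~\cite{DKU19}.

The circular operator $Z$ has spectrum $\overline\D$ and uniform Brown measure.
Thus $\Delta(Z-z)=e^{(|z|^2-1)/2}\ge|z|$ on $\overline\D$, and $\Delta(Z-z)=|z|$ elsewhere.
By Theorem~\ref{thm:nil}, $Z$ is a norm limit of nilpotent elements of the free group factor it generates.
\end{example}

\begin{example}
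If $Q\in\M$ is injective and quasinilpotent, then Theorems~\ref{thm:main} and~\ref{thm:nil} give $\overline{\Sim(Q)}=\overline{\Nil}$.
This applies to the operators of~\cite{O26}.
Although they have no nontrivial invariant projections, each of their similarity orbits comes arbitrarily close to every s.o.t.-quasinilpotent element of $\Rc$.
\end{example}

When there are eigenvalues, the dimensions of the generalized kernels give further invariants.
In contrast with the case of matrices, even these are not enough.

\begin{example}\label{ex:eig}
Write $\M=M_2(\mathcal N)$, let $a\in\mathcal N$ be positive, injective and not invertible, and put
\[
T=\begin{pmatrix}0&a\\0&0\end{pmatrix},\qquad X=\begin{pmatrix}0&1\\0&0\end{pmatrix}.
\]
These have the same spectrum and Brown measure, and their corresponding powers have kernels of equal trace.
An operator at distance less than $1$ from $X$ is bounded below on a projection of trace $1/2$.
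If its range projection has trace $1/2$, it must then have closed range.
No element of $\Sim(T)$ has closed range, so $X\notin\overline{\Sim(T)}$.
\end{example}

\begin{ques}
For arbitrary $T\in\M$, is $\overline{\Sim(T)}$ described by conditions {\rm(a)} and {\rm(b)} of Theorem~\ref{thm:main}, together with Cuntz subequivalence of $|(X-\lambda)^k|$ to $|(T-\lambda)^k|$ for all $\lambda\in\C$ and $k\ge1$?
\end{ques}

\end{document}
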